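# The true order of the error term in decomposable form inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be an integral decomposable form of finite type, of degree $d$ in $n$ variables. Thunder proved that the number of integer solutions of $|F(\mathbf x)|\le m$ is asymptotic to the volume of the real solutions, with an error bound larger than $m^{(n-1)/d}$. We show that for every fixed $F$ the error is smaller than $m^{(n-1)/d}$ by a power of $m$. Either it is $O(m^{(n-4/3)/d+\varepsilon})$, or we find its exact order of magnitude.

For $d\ge 2n(n-1)$ we determine the best exponent valid for all such forms. For binary forms of degree $d\ge4$ this replaces Mahler's $O(m^{1/(d-1)})$ by the sharp bound $O(m^{1/d-1/d^2})$.

## Introduction

Let $F(\mathbf X)=\prod_{i=1}^dL_i(\mathbf X)\in\mathbb Z[\mathbf X]$ be a product of complex linear forms in $n>1$ variables. Write $N_F(m)$ for the number of $\mathbf x\in\mathbb Z^n$ with
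$$|F(\mathbf x)|\le m,\tag{1}$$
and $V(F)$ for the volume of $\{\mathbf x\in\mathbb R^n:|F(\mathbf x)|\le1\}$. The form is of *finite type* if this volume is finite for the restriction of $F$ to every nonzero rational subspace, including $\mathbb R^n$. Our subject is the remainder
$$R_F(m)=N_F(m)-m^{n/d}V(F).$$

For irreducible binary forms of degree at least 3, Mahler [M] obtained $R_F(m)=O(m^{1/(d-1)})$. Ramachandra [R] gave an asymptotic formula for certain norm forms with $d\ge8n^6$. Thunder [T1] proved that $N_F(m)$ is finite for all $m$ exactly when $F$ is of finite type. He showed that then $N_F(m)=O(m^{n/d})$ and, for $d>n$,
$$R_F(m)=O\big(m^{(n-1)/(d-a(F))}(1+\log m)^{n-2}\big),\qquad 1\le a(F)<d/n,$$
with a constant polynomial in the height of $F$. In [T2] he gave an estimate independent of the height when $n$ and $d$ are coprime. Stewart [St] extended the estimate of [T1] to some forms with rational zeros.

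All of these error terms exceed $m^{(n-1)/d}$. No estimate uniform in $F$ can go below that order, since a hyperplane may hold that many solutions while $V(F)$ is tiny [T2]. Here we fix $F$ and ask how large $R_F(m)$ really is. Implicit constants may depend on $F$ and $\varepsilon$. Put
$$s=\Big\lfloor\frac{d-n}{n-1}\Big\rfloor,\qquad \beta_0=\frac{n(n-1)}{2d},\qquad \gamma_0=\frac{d-(n-1)s}{d-s},\qquad \delta=\min\{\beta_0,\gamma_0\}.$$

**Theorem 1.** *Let $d\ge2n(n-1)$. Every decomposable form $F$ of finite type, of degree $d$ in $n$ variables, satisfies*
$$R_F(m)\ll m^{(n-1-\delta)/d}(1+\log m)^{n-2}.$$
*The logarithmic factor can be omitted if $n\ge6$. For every such $n$ and $d$ there is a form of finite type for which $R_F(m)$ is not $o(m^{(n-1-\delta)/d})$.*

We have $\delta=\beta_0$ for $n\le3$ and $\delta=\gamma_0$ for $n\ge6$. These two numbers reflect two different sources of error. The hypersurface $|F|=1$ may be very flat at a point with rational normal. A cusp of the region (1) may also run along a rational hyperplane. In Section 1 we measure these effects by invariants $\beta(F)$ and $\gamma(F)$.

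**Theorem 2.** *Let $F$ be of finite type and put $\kappa=\min\{\beta(F),\gamma(F)\}$. If $\kappa<1/3$, there is an integer $k$ with $0\le k\le n-2$ such that*
$$0<\limsup_{m\to\infty}\frac{|R_F(m)|}{m^{(n-1-\kappa)/d}(\log m)^k}<\infty.$$
*If $\kappa\ge1/3$, then $R_F(m)\ll m^{(n-4/3)/d+\varepsilon}$.*

**Theorem 3.** *Every $F$ of finite type satisfies*
$$\beta(F)\ge\min\{1,\beta_0\},\qquad \gamma(F)\ge\min\{1/(n-1),\gamma_0\}.$$
*If the discriminant is nonzero (any $n$ factors are independent) and $d\ge3n-4$, then $\gamma(F)\ge1/3$.*

Thus there is a power saving over $m^{(n-1)/d}$ in every degree.

**Corollary.** *If $F$ is of finite type with nonzero discriminant and $d>3n(n-1)/2$, then*
$$R_F(m)\ll m^{\frac{n-1}d-\frac{n(n-1)}{2d^2}}(1+\log m)^{n-2}.$$
*The exponent is attained by the norm form of $X_1+2^{1/d}X_2+\dots+2^{(n-1)/d}X_n$.*

Unlike Thunder's constants, ours are ineffective. We do not find the true order when $\kappa\ge1/3$, a case which contains the Gauss circle problem. We also leave open whether the logarithm in Theorem 1 is needed for $n=3,4,5$.

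For compact domains the effect of flat points is classical; see Randol [Ra] and Colin de Verdière [C]. Müller and Nowak [MN] used Diophantine approximation at flat points of irrational slope in the plane. We also borrow Hecke's device of integrating a theta series over a torus, and the method of atoms from graph connectivity [H].

Section 1 defines the invariants, and Section 2 studies a family of norms attached to $F$. Section 3 bounds $\beta(F)$ by reduction modulo a prime, and Section 4 bounds $\gamma(F)$. Section 5 counts lattice points under a small piece of hypersurface. The remainder is estimated from above in Section 6 and from below in Section 7. The theorems are deduced in Section 8.

## 1. Definitions and a submodular function

Unless stated otherwise, $F$ is of finite type. Put $r=n-1$, $\rho=|F|^{1/d}$ and $e(v)=e^{2\pi iv}$. Then $\rho\ge1$ on $\mathbb Z^n\setminus\{\mathbf0\}$. We work with
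$$E(B)=\#\{\mathbf x\in\mathbb Z^n\setminus\{\mathbf 0\}:\rho(\mathbf x)\le B\}-V(F)B^n=R_F(B^d)-1.$$
After changing the sign of $F$ if necessary, we may assume that the $L_i$ have algebraic coefficients and that $\overline{L_i}=L_{\bar\imath}$ for an involution $i\mapsto\bar\imath$.

Subspaces are complex subspaces of $\mathbb C^n$. They are *real* or *rational* if defined over $\mathbb R$ or $\mathbb Q$. The *conjugates* of a subspace are its images under the automorphisms of $\mathbb C$. Let $w(Z)$ be the number of $i$ for which $L_i$ does not vanish identically on $Z$.

By [T1, Proposition and Lemmas 10–12], a form is of finite type if and only if it has no nontrivial rational zero and
$$w(Z)>d\,\frac{\dim Z}{\dim U}\qquad\text{for all rational $U$ and all real $Z$ with }0\ne Z\subsetneq U.\tag2$$

For nonempty $S\subseteq\{1,\dots,d\}$, the common kernel $Z_S$ of the $L_i$ with $i\in S$ is called an *edge*. For a rational hyperplane $W$ put
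$$\gamma_W=\min_Z\Big(r-\frac{d\dim Z}{w(Z)}\Big),$$
where $Z$ runs over the nonzero real edges contained in $W$. These edges are proper subspaces of $W$, so $\gamma_W>0$ by (2). Let $k_W+1$ be the largest number of members of a chain of such edges attaining the minimum. If there is no such edge, put $\gamma_W=r$. Define
$$\gamma(F)=\min_W\gamma_W.$$

The hypersurface $\Sigma=\{\mathbf x\in\mathbb R^n:\rho(\mathbf x)=1\}$ is smooth by Euler's identity. Near $P\in\Sigma$ it is, after permuting coordinates, a graph $x_n=g(\mathbf y)$. Let $\phi$ be $g$ minus its Taylor polynomial of degree one at $P$. On the tangent hyperplane at $P$, parametrized by $\mathbf y$, the function $F-F(P)$ is $\phi$ times a nonvanishing analytic function. Since the $L_i$ have rank $n$, it follows that $\phi\not\equiv0$.

Resolution of singularities gives a number $\beta_P>0$ and an integer $0\le k_P\le r-1$ with the following properties ([AGV, Chap. 7], [G]). In every sufficiently small neighbourhood of the point,
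$$\operatorname{vol}\{|\phi|\le1/T\}\asymp T^{-\beta_P}(\log T)^{k_P}\qquad(T\to\infty).\tag3$$
For smooth $\Psi$ supported sufficiently near the point,
$$\int\Psi(\mathbf y)e(T\phi(\mathbf y))\,d\mathbf y\ll T^{-\beta_P}(\log 2T)^{k_P}\qquad(T\ge1).\tag4$$
Define $\beta(F)=\inf\beta_P$, taken over the points $P$ with *rational normal*, meaning a normal proportional to an integer vector.

**Lemma 1.** *Let $F$ have no nontrivial rational zero, but not necessarily be of finite type. Let $U\ne0$ be rational, and put $h(Z)=w(Z)-d\dim Z/\dim U$ for $Z\subseteq U$. Then $h\ge0$ and*
$$h(Z+Z')+h(Z\cap Z')\le h(Z)+h(Z').\tag5$$

*Proof.* The inequality (5) holds for the contribution of each factor to $w$, and with equality for $\dim$. Hence the sum $Z$ of all subspaces minimizing $h$ also minimizes $h$. It equals all its conjugates, so it is rational. Therefore $Z=0$ or $w(Z)=d$, and in both cases $h(Z)\ge0$. ∎

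## 2. Inequalities involving a family of norms

Let $\mathcal T$ be the space of $t\in\mathbb R^d$ with $\sum t_i=0$ and $t_{\bar\imath}=t_i$. Give it a Lebesgue measure and the sup norm $|t|$. Implicit constants never depend on $t$. Define a Euclidean norm on $\mathbb R^n$ by
$$\|\mathbf x\|_t^2=\sum_ie^{-2t_i}|L_i(\mathbf x)|^2.$$
The arithmetic-geometric inequality gives $\|\mathbf x\|_t\ge\sqrt d\,\rho(\mathbf x)$. If $F(\mathbf x)\ne0$, equality holds at
$$t(\mathbf x)=\big(\log(|L_i(\mathbf x)|/\rho(\mathbf x))\big)_i.$$

For rational $U$ let $\Delta_U(t)$ be the covolume of $U\cap\mathbb Z^n$ in this norm, with $\Delta_0=1$ and $\Delta=\Delta_{\mathbb C^n}$. The successive minima of $\mathbb Z^n$ satisfy
$$1\le\lambda_1\le\dots\le\lambda_n,\qquad\lambda_1\cdots\lambda_n\asymp\Delta.$$
In the dual norm $\|\cdot\|_t^*$ the minima are $\lambda_j^*\asymp1/\lambda_{n+1-j}$, and $U^\perp\cap\mathbb Z^n$ has covolume $\Delta_U/\Delta$. For a rational hyperplane $W$ put
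$$\Phi_W(Y)=\int_{\Delta(t)/\Delta_W(t)\ge Y}\frac{dt}{\Delta(t)}.$$

**Lemma 2.** *For each rational $U\ne0$ there is a $c>0$ with $\Delta_U(t)\gg e^{c|t|}$. If $\gamma_W<r$, then for large $Y$*
$$\Phi_W(Y)\asymp Y^{-1-\gamma_W}(\log Y)^{k_W}.$$
*If $\gamma_W=r$, then $\Phi_W(Y)\ll Y^{-1-r+\varepsilon}$.*

*Proof.* Ordering the coordinates divides $\mathcal T$ into simplicial cones
$$t=\sum_jc_j\Big(\frac{|S_j|}d\mathbf 1-\mathbf 1_{S_j}\Big),\qquad c_j\ge0,$$
where $S_1\subset S_2\subset\cdots$ is a maximal chain of nonempty proper subsets stable under the involution.

By the Cauchy–Binet formula, $\log\Delta_U(t)=\max_I(-\sum_{i\in I}t_i)+O(1)$, where $(L_i)_{i\in I}$ runs over the bases of the dual of $U$ among the factors. One basis maximizes all the $|I\cap S_j|$ at once. Hence
$$\log\Delta_U(t)=\sum_jc_ja_U(S_j)+O(1),\qquad a_U(S)=\Big(1-\frac{|S|}d\Big)\dim U-\dim(U\cap Z_S).$$
By (2), each $a_U(S_j)$ is positive. This proves the first assertion.

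Put $a_j=a_{\mathbb C^n}(S_j)$ and $b_j=a_j-a_W(S_j)$. On one cone we must integrate $\exp(-\sum a_jc_j)$ over $\sum b_jc_j\ge\log Y+O(1)$. Up to a constant, this is a tail probability for a linear combination of independent exponential variables. It vanishes for large $Y$ if no $b_j$ is positive. Otherwise it is $\asymp Y^{-\mu}(\log Y)^k$, where $\mu$ is the least $a_j/b_j$ with $b_j>0$, attained $k+1$ times.

Now $b_j>0$ exactly when $Z=Z_{S_j}$ lies in $W$, and then
$$\frac{a_j}{b_j}=n-\frac{d\dim Z}{d-|S_j|}.$$
This is $n$ if $Z=0$. Otherwise $d-|S_j|\ge w(Z)$, with equality exactly when $S_j$ indexes all the factors vanishing on $Z$. Summing over the cones gives the lemma. ∎

We use Schmidt's Subspace Theorem [S]. It states that for $k\ge2$ independent algebraic linear forms $M_j$ on a rational space of dimension $k$, the integer solutions of $\prod|M_j(\mathbf x)|<|\mathbf x|^{-\varepsilon}$ lie in finitely many proper rational subspaces.

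Fix finitely many algebraic forms $M_j$, and consider all norms $\|\mathbf x\|^2=\sum a_j^2|M_j(\mathbf x)|^2$ with $a_j>0$. Let $U$ be rational of dimension $k\ge2$. Then every $\mathbf x\in U\cap\mathbb Z^n$ outside finitely many proper rational subspaces satisfies
$$\|\mathbf x\|^k\gg|\mathbf x|^{-\varepsilon}\operatorname{covol}(U\cap\mathbb Z^n)\tag6$$
for all these norms simultaneously. Indeed, we may take the $M_j$ real by separating real and imaginary parts. The covolume is then comparable to the largest product of $k$ weights $a_j$ whose forms are independent on $U$, and we apply the Subspace Theorem to each such set of forms.

**Lemma 3.** *(a) For $\mathbf x\in\mathbb Z^n\setminus\{\mathbf0\}$ we have $|t(\mathbf x)|\ll\log(2\rho(\mathbf x))$.*

*(b) There is a finite set $\mathcal W$ of rational hyperplanes such that, for every $t$, either $\lambda_n\ll\Delta^{3/4}$, or $\lambda_n\asymp\Delta/\Delta_W$ for some $W\in\mathcal W$.*

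*Proof.* (a) We prove this on each rational $U$ by induction on $k=\dim U$. If $k=1$, then $t(\mathbf x)$ is constant. If $k\ge2$, apply (6) with $t=t(\mathbf x)$. Lemma 2 and the bound $|\mathbf x|\ll\rho(\mathbf x)e^{|t|}$ give $\rho(\mathbf x)^{k+\varepsilon}\gg e^{(c-\varepsilon)|t|}$ outside finitely many proper subspaces. The induction hypothesis handles those.

(b) By duality it suffices to show that only finitely many primitive $\xi\in\mathbb Z^n$ satisfy $\|\xi\|_t^*\le\Delta(t)^{-3/4}$ for some $t$. Suppose there are infinitely many. Take a rational subspace $U^\perp$ of least dimension $k$ containing infinitely many of them, so that $k\ge2$.

For these vectors $|\xi|\ll e^{|t|}\ll\Delta^C$ with $C$ fixed. In particular $\Delta\to\infty$. By Cauchy–Binet,
$$(\|\xi\|^*_t)^2=\Delta^{-2}\sum_{|I|=n-1}e^{-2\sum_{i\in I}t_i}\,|\det((L_i)_{i\in I},\xi)|^2,$$
so (6) applies to the dual norms. By the minimality of $k$, all but finitely many of our vectors in $U^\perp$ satisfy
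$$\Delta^{-3/2}\ge(\|\xi\|_t^*)^k\gg|\xi|^{-\varepsilon}\Delta_U/\Delta\gg\Delta^{-1-C\varepsilon}.$$
This is impossible for small $\varepsilon$. ∎

## 3. Bounds for flat points

Let $f$ be a nonzero real polynomial in $r$ variables vanishing at $0$. Its volume exponent, defined as in (3), is at least its complex log canonical threshold $\operatorname{lct}_0(f)$. Indeed, both are minima of the same ratios attached to the divisors of a resolution defined over $\mathbb R$, and for the volume exponent only divisors with real points compete.

We also use the fact that the $F$-pure threshold is at most the log canonical threshold ([TW], [MTW]), in the following form. Let $f\ne0$ vanish at $0$ and have coefficients in a finitely generated ring $A\subset\mathbb C$. After one nonzero element of $A$ is inverted, the reduction of $f$ modulo any maximal ideal, of residue characteristic $p$, satisfies
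$$f^N\notin(y_1^p,\dots,y_r^p)\quad\Longrightarrow\quad N/p\le\operatorname{lct}_0(f).\tag7$$

**Lemma 4.** *For every $P\in\Sigma$ we have $\beta_P\ge\min\{1,\beta_0\}$.*

*Proof.* On the tangent hyperplane, with $P$ as origin, $F/F(P)$ equals
$$G=\prod_{i=1}^d(1+\ell_i),$$
where the linear forms $\ell_i$ have rank $r$. It suffices to bound $\operatorname{lct}_0(G-1)$. After renumbering and a complex change of coordinates, $\ell_j=y_j$ for $j\le r$.

Reduce to a field $K$ of large characteristic $p$, and work in the graded ring
$$\mathcal R=K[y_1,\dots,y_r]/(y_1^p,\dots,y_r^p).$$
Put $N=\lfloor\min\{p-1,\beta_0p-r\}\rfloor$. By (7), it is enough to show that $(G-1)^N\ne0$ in $\mathcal R$ and then let $p\to\infty$. Suppose that $(G-1)^N=0$, and put
$$\Lambda=\sum_{j=1}^{p-1}(-1)^{j-1}\frac{(G-1)^j}j.$$
Then $\Lambda^N=0$, and $G^a=\sum_{j<N}a^j\Lambda^j/j!$ for all positive integers $a$.

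We first show that $\Lambda$ has degree at most $p$. The partial derivatives act on $\mathcal R$. Since $(G-1)^{p-1}=0$ and $\ell_i^p=0$,
$$\partial_j\Lambda=\frac{\partial_jG}G=\sum_{i=1}^d(\partial_j\ell_i)\sum_{k=0}^{p-1}(-\ell_i)^k.$$
This has degree at most $p-1$. An element of $\mathcal R$ whose partial derivatives all vanish is constant, so the homogeneous parts of $\Lambda$ of degree above $p$ are zero.

Next consider the pairs of integers $(a,i)$ with
$$a\ge1,\qquad i\ge0,\qquad ad+ip<rp.$$
They have $a<p$ and $i<r$, and their number is at least
$$\sum_{j=1}^r(jp/d-1)=\beta_0p-r\ge N.$$
We claim that the corresponding truncated series $e^{aT}T^i$ span $K[T]/(T^N)$. A linear functional on this space has the form $Q(d/dT)|_{T=0}$ with $\deg Q<N$, and its value at $e^{aT}T^i$ is $Q^{(i)}(a)$. If all these values vanish, then $Q$ has at least $N$ zeros counted with multiplicity. So $Q=0$, which proves the claim.

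In particular, there is an identity $1=\sum c_{a,i}G^a\Lambda^i$ in $\mathcal R$. Divide it by $(1+y_1)\cdots(1+y_r)$, which is a factor of $G$. Each term on the right then has degree at most $ad-r+ip<r(p-1)$. But the left side contains the term $\pm(y_1\cdots y_r)^{p-1}$. This is a contradiction. ∎

**Lemma 5.** *Let $d>(n+1)^2/4$ and $\theta=2^{1/d}$. The norm form $F$ of $X_1+\theta X_2+\dots+\theta^rX_n$ is of finite type, has nonzero discriminant, and satisfies $\beta(F)\le\beta_0$.*

*Proof.* The form has no nontrivial rational zero, and any $n$ factors are independent by Vandermonde's determinant. If $\dim Z=z\ge1$, then
$$w(Z)\ge d-(n-z)>\frac{dz}{z+1},$$
because $(n-z)(z+1)<d$. This gives (2).

The polynomial $F(1,y_1,\dots,y_r)$ is unchanged by $y_j\mapsto\zeta^jy_j$ whenever $\zeta^d=1$. If $y_j$ has weight $j$, each nonconstant monomial therefore has weight at least $d$. So the tangent hyperplane at $P=(1,0,\dots,0)$ is $x_1=1$. Also $F(1,\mathbf y)-1\ll1/T$ on the box $|y_j|\le T^{-j/d}$, whose volume is $2^rT^{-\beta_0}$. ∎

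## 4. Bounds for cusps

In this section $r\ge2$. Put $D=d-rs$. This is the least integer at least $n$ that is congruent to $d$ modulo $r$. Hence
$$n\le D\le2r,\qquad\gamma_0=\frac{rD}{(r-1)d+D}.\tag8$$

**Lemma 6.** *Let $Z$ be a nonzero real edge in a rational hyperplane $W$. With $h$ as in Lemma 1 for $U=W$,*
$$h(Z)\ge\min\Big\{\frac d{r(r+1)},\frac Dr\Big\}.$$

*Proof.* Call $Y\subseteq W$ *closed* if it is the common kernel in $W$ of the factors vanishing on it. There are finitely many closed subspaces, and $Z$ is one of them. Any $Y$ with $h(Y)<d/r$ is closed, since otherwise that common kernel would have $h<0$.

By (5), the zeros of $h$ are stable under sums and intersections. Let $W_1$ be a minimal nonzero subspace with $h(W_1)=0$. The sum of its conjugates is rational and has $h=0$, so it is $W$. By minimality,
$$W=W_1\oplus\dots\oplus W_g$$
for suitable conjugates $W_j$. As $\sum w(W_j)=d$, each factor is nonzero on exactly one summand. Thus every closed $Y$ is the sum of the $Y\cap W_j$, and $h(Y)=\sum h(Y\cap W_j)$. In particular, the $W_j$ are all the conjugates of $W_1$.

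By (2), $h(Z)>0$. Hence $h(Z)\ge\eta$, where $\eta>0$ is the minimum of $h$ on the nonzero proper subspaces of $W_1$. Suppose that $\eta<d/(r(r+1))$. We must show that $\eta\ge D/r$.

We first construct a decomposition
$$W=A_1\oplus\dots\oplus A_l,\qquad \eta=h(A_1)\ \text{ or }\ \eta=h(A_2\oplus\dots\oplus A_l),\tag9$$
whose summands form a full set of conjugates. Among the subspaces of $W_1$ with $h=\eta$, let $A$ have least dimension and $C$ have greatest dimension.

*Case 1: $2\dim A\le\dim W_1$.* Distinct conjugates of $A$ meet trivially. Otherwise their sum would be a proper subspace of one $W_j$, and by (5) their intersection would contradict the choice of $A$.

Suppose the conjugates are not independent, and take a minimal dependent family $A_1,\dots,A_j$. Then $j\ge3$. The space of relations $\mathbf x_1+\dots+\mathbf x_j=0$ with $\mathbf x_i\in A_i$ has some dimension $b\ge1$. By minimality it projects isomorphically onto a subspace $B_i$ of each $A_i$. A factor which is nonzero on one $B_i$ is nonzero on at least two. Therefore
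$$w\Big(\sum A_i\Big)\le\sum w(A_i)-\tfrac12\sum w(B_i).$$
Since $w(B_i)\ge db/r+\eta$ and $\dim\sum A_i=j\dim A-b$, we get
$$0\le h\Big(\sum A_i\Big)\le j\eta+\frac{db}r-\frac j2\Big(\frac{db}r+\eta\Big).$$
This gives $\eta\ge d/(3r)$, contrary to our assumption.

So the conjugates of $A$ are independent. Their sum is rational and has $h\le r\eta<d/r$. It must be $W$, and (9) holds.

*Case 2: $2\dim A>\dim W_1$.* Put $C'=C\oplus W_2\oplus\dots\oplus W_g$, so that $h(C')=\eta$. Let $a$ be its codimension in $W$ and $l$ its number of conjugates.

Two distinct conjugates of $C$ in the same $W_j$ meet nontrivially. By (5) and the choice of $C$, they span $W_j$. Thus any two distinct conjugates of $C'$ span $W$, and no factor vanishes on both. Exactly $da/r-\eta>0$ factors vanish on $C'$, so
$$l(da/r-\eta)\le d.$$
If $la\ge r+1$, this gives $\eta\ge d/(r(r+1))$. Hence $la\le r$. On the other hand, the intersection of the conjugates of $C'$ is rational and a factor vanishes on it, so it is zero. Therefore $la=r$, and the annihilators of these conjugates decompose the dual of $W$ as a direct sum. The dual decomposition gives (9).

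Now let $D'$ be the number of factors which are nonzero on at least two summands in (9). Each summand carries $(d-D')/l$ of the other factors. Counting gives
$$h(A_2\oplus\dots\oplus A_l)=D'/l,\qquad h(A_1)\ge D'/l,$$
and both values are zero if $D'=0$. Hence $D'>0$ and $\eta\ge D'/l$.

The common kernel in $\mathbb C^n$ of these $D'$ factors is rational, so it is zero. Thus $D'\ge n$. If $l=r$, then $D'\equiv d\pmod r$, so $D'\ge D$. Otherwise $l$ is a proper divisor of $r$, and $\eta\ge2n/r>D/r$. ∎

**Lemma 7.** *If $r\ge2$ and $s\ge2$, there is a form of finite type with $\gamma(F)\le\gamma_0$.*

*Proof.* Let $\omega_1,\dots,\omega_r$ be an integral basis of a real number field $K$ of degree $r$. Let $\alpha$ be an algebraic integer of degree $s$ over $K$. Let $\vartheta$ be an algebraic integer of degree $D$ whose minimal polynomial has Galois group $S_D$. Put $F=F_1F_2$, where
$$F_1=N_{K(\alpha)/\mathbb Q}(\omega_1X_1+\dots+\omega_rX_r+\alpha X_n),\qquad F_2=N_{\mathbb Q(\vartheta)/\mathbb Q}(X_1+\vartheta X_2+\dots+\vartheta^rX_n).$$
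Neither form has a nontrivial rational zero. By Lemma 1, it suffices to verify each instance of (2) for one of them. Write $k=\dim U$ and $z=\dim Z$.

Some $k$ factors of $F_2$ are independent on $U$. By the action of $S_D$, any $k$ are. Thus at least $D-k+z$ of them are nonzero on $Z$. This exceeds $Dz/k$ unless $D=k=n$.

In that remaining case put $c=n-z$. The factors of $F_1$ form $r$ pencils of $s$ members each, and every pencil has $X_n$ in its span. At most $c$ of these factors vanish on $Z$ if $X_n$ does not, and at most $(c-1)s$ if it does. Both numbers are less than $crs/n$. This is (2) for $F_1$.

Finally, the real edge $X_n=\sum\omega_jX_j=0$ lies in a rational hyperplane, has dimension $r-1$, and has $w\le d-s$. Hence $\gamma(F)\le r-d(r-1)/(d-s)=\gamma_0$. ∎

## 5. Auxiliary results on lattice points

A *patch* consists of a closed cube $Q\subset\mathbb R^r$, a function $g$ analytic and semialgebraic near $Q$, and a smooth $\Psi\ge0$ with compact support in $Q^\circ\times\mathbb R$. For $Y\ge1$ and $\alpha\in\mathbb R^n$, write $\mathbf u=(\mathbf u',u_n)$ and put
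$$\mathcal D(Y)=\sum_{\substack{\mathbf u\in\alpha+\mathbb Z^n\\u_n\le Yg(\mathbf u'/Y)}}\Psi(\mathbf u/Y)-Y^n\int_{u_n\le g(\mathbf u')}\Psi(\mathbf u)\,d\mathbf u.$$
By *complexity* we mean the number and degrees of the polynomials describing a semialgebraic set or graph. See [BCR] for the semialgebraic facts used below.

**Lemma 8.** *(a) If $|\nabla^2g|\ge c>0$ on $Q$, then $\mathcal D(Y)\ll Y^{r-1/3}$. The constant depends only on $n$, $c$, the complexity of $g$, the sizes of $Q$ and of the support of $\Psi$, and bounds for finitely many derivatives of $g$ and $\Psi$.*

*(b) If the graph of $g$ lies in $\Sigma$ and $\alpha=0$, there is a finite set of points $P\in\Sigma$ with rational normal such that*
$$\mathcal D(Y)\ll Y^{r-1/3+\varepsilon}+\sum_PY^{r-\beta_P}(\log2Y)^{k_P}.$$

*Proof.* Put $\mathbf y=\mathbf u'/Y$, $\Psi_0(\mathbf y)=\Psi(\mathbf y,g(\mathbf y))$ and $\langle v\rangle=v-\lfloor v\rfloor-\frac12$. By Euler–Maclaurin summation, the sum over $u_n$ is
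$$Y\int_{-\infty}^{g(\mathbf y)}\Psi(\mathbf y,v)\,dv-\Psi_0(\mathbf y)\langle Yg(\mathbf y)-\alpha_n\rangle+O(1/Y).$$
Sum the first term over $\mathbf u'$ by Poisson's formula. In the second, bound $\langle v\rangle$ above and below by Vaaler's trigonometric polynomials [GK, Appendix]. This gives
$$\mathcal D(Y)\ll Y^{r-1/3}+\sum_{1\le q\le Y^{1/3}}\frac{|S_q(Q)|}q,\qquad S_q(\Omega)=\sum_{\mathbf u'/Y\in\Omega}\Psi_0(\mathbf u'/Y)\,e(qYg(\mathbf u'/Y)).\tag{10}$$

We need three classical facts about a sum $\sum e(f(u))$ over an interval of length $O(Y)$ ([GK, Chap. 2], [Ti, Lemma 4.8]):

- It is $O(Y\mu^{1/2}+\mu^{-1/2})$ if $|f''|\asymp\mu$.
- It is $O(1/\theta)$ if $f'$ is monotone and stays at distance at least $\theta$ from $\mathbb Z$.
- It equals the corresponding integral up to $O(1)$ if $f'$ is monotone and $|f'|\le1/2$.

All sets $\Omega$ below have bounded complexity. So they meet each line in $O(1)$ intervals, on which we may assume that the relevant derivatives are monotone. The weight $\Psi_0$ is inserted by partial summation.

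Suppose $|\nabla^2g|\gg\eta$ on $\Omega$. At each point, the second derivative in one of the directions $\mathbf e_i$, $\mathbf e_i+\mathbf e_j$ has modulus $\gg\eta$. Divide $\Omega$ according to this direction, and dyadically according to the size of the derivative. Apply the first fact on the $O(Y^{r-1})$ lattice lines in that direction. Summing the geometric series gives
$$S_q(\Omega)\ll Y^{r-1}\Big((qY)^{1/2}+\big(Y/(q\eta)\big)^{1/2}\Big).\tag{11}$$
With $\Omega=Q$, this and (10) prove (a).

For (b), let $\mathcal A$ be the set of values of $\nabla g$ at the points of $Q$ where $\nabla^2g=0$. By (a) we may assume it is nonempty. The points of $\Sigma$ where the second fundamental form vanishes form a semialgebraic set, and the normal is constant on each of its finitely many components. The set of these normals is finite and semialgebraic over $\mathbb Q$. Hence $\mathcal A$ is a finite set of algebraic vectors.

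We claim that on $Q$
$$\operatorname{dist}(\nabla g,\mathcal A)\ll|\nabla^2g|.\tag{12}$$
If not, the curve selection lemma gives an analytic arc $\mathbf y(v)$ along which the ratio of the right side to the left tends to zero as $v\to0^+$. Then $\nabla^2g(\mathbf y(0))=0$, and $|\nabla^2g(\mathbf y(v))|$ is nondecreasing for small $v$. Integration gives
$$|\nabla g(\mathbf y(v))-\nabla g(\mathbf y(0))|\ll v\,|\nabla^2g(\mathbf y(v))|,$$
a contradiction.

Fix $q$ and put $\eta=c'q^{-2-\varepsilon}$ with $c'$ small. The sets $\Omega_{\mathbf a}=\{|\nabla g-\mathbf a|_\infty\le\eta\}$, for $\mathbf a\in\mathcal A$, are disjoint. By (11) and (12), the complement of their union contributes $O(Y^{r-1/2}q^{1/2+\varepsilon})$ to $S_q(Q)$.

If $q\mathbf a\notin\mathbb Z^r$, some $qa_j$ is at distance at least $2q\eta$ from $\mathbb Z$. This is clear for rational $\mathbf a$, and is Roth's theorem otherwise. The second fact, in the direction $\mathbf e_j$, gives
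$$S_q(\Omega_{\mathbf a})\ll Y^{r-1}q^{1+\varepsilon}.$$

If $q\mathbf a\in\mathbb Z^r$, we may replace $g$ in the exponential by $g_{\mathbf a}=g-\mathbf a\cdot\mathbf y$. Apply the third fact one variable at a time, as in [T1, Lemma 14]. We obtain
$$S_q(\Omega_{\mathbf a})=Y^r\int_{\Omega_{\mathbf a}}\Psi_0\,e(qYg_{\mathbf a})\,d\mathbf y+O(Y^{r-1}).$$
Outside $\Omega_{\mathbf a}$ some partial derivative of $g_{\mathbf a}$ exceeds $\eta$ in modulus. By the first derivative test, extending the integral to $Q$ changes it by $O(1/(qY\eta))$.

The critical points of $g_{\mathbf a}$ in $Q$ form a compact set, and they correspond to points of $\Sigma$ with rational normal. A partition of unity and (4) bound the integral over $Q$ by a finite sum of terms $O((qY)^{-\beta_P}(\log2qY)^{k_P})$. The points $P$ do not depend on $q$ or $Y$.

Altogether,
$$S_q(Q)\ll Y^{r-1/2}q^{1/2+\varepsilon}+\sum_PY^r(qY)^{-\beta_P}(\log2qY)^{k_P}.$$
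Inserting this in (10) proves (b). ∎

## 6. Estimating the remainder from above

Fix a smooth, compactly supported $\psi\ge0$ on $\mathcal T$ with integral 1. Put $\psi_t(\mathbf x)=\psi(t(\mathbf x)-t)$ when $F(\mathbf x)\ne0$, and $\psi_t(\mathbf x)=0$ otherwise. These functions are even, homogeneous of degree zero, and smooth away from the origin. We have $\int\psi_t\,dt=1$ wherever $F\ne0$.

On the support of $\psi_t$,
$$e^{-t_i}|L_i(\mathbf x)|\asymp\rho(\mathbf x)\asymp\|\mathbf x\|_t\qquad\text{for all }i.\tag{13}$$
Take any linear coordinates $\mathbf u$ with $|\mathbf u|\asymp\|\mathbf x\|_t$. In these coordinates the forms $e^{-t_i}L_i$ have bounded coefficients. So (13) shows that all derivatives of $\rho$ and $\psi_t$ are bounded, uniformly in $t$, within a fixed distance of the part of the support where $|\mathbf u|\asymp1$.

The next lemma says that $\Sigma$ is uniformly curved in the cusps.

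**Lemma 9.** *If $\mathbf x\in\Sigma$ and $|t(\mathbf x)|$ is sufficiently large, there is a $\mathbf v\in\mathbb R^n$ with $\|\mathbf v\|^2_{t(\mathbf x)}\le2d$ and $|\partial_{\mathbf v}^2\rho(\mathbf x)|\ge1/(2d^2)$.*

*Proof.* With $z_i=L_i(\mathbf v)/L_i(\mathbf x)$ we have
$$\|\mathbf v\|^2_{t(\mathbf x)}=\sum|z_i|^2,\qquad\partial^2_{\mathbf v}\rho(\mathbf x)=\Big(\frac1d\sum z_i\Big)^2-\frac1d\sum z_i^2.$$
Suppose the lemma fails along a sequence with $|t(\mathbf x)|\to\infty$. Then $|\mathbf x|\to\infty$, and we may assume that $\mathbf x/|\mathbf x|\to\mathbf x_0$, where $F(\mathbf x_0)=0$. Take $\mathbf v=|\mathbf x|\mathbf x_0$. Then $z_i=0$ if $L_i(\mathbf x_0)=0$, and $z_i\to1$ otherwise. Hence $\partial_{\mathbf v}^2\rho\to\sigma^2-\sigma$ for some $\sigma\in[1/d,1-1/d]$. This is a contradiction. ∎

**Lemma 10.** *There are finitely many points $P$ with rational normal and $\beta_P<1/3$, and finitely many rational hyperplanes $W$ with $\gamma_W<1/3$, such that for $B\ge2$*
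$$E(B)\ll B^{r-1/3+\varepsilon}+\sum_PB^{r-\beta_P}(\log B)^{k_P}+\sum_WB^{r-\gamma_W}(\log B)^{k_W}.\tag{14}$$

*Proof.* For smooth $\chi\ge0$ with compact support in $(0,\infty)$, put
$$E_\chi(B)=\sum_{\mathbf x\in\mathbb Z^n,\ \rho(\mathbf x)\le B}\chi(\rho(\mathbf x)/B)-\int_{\rho\le B}\chi(\rho/B)\,d\mathbf x.$$
If $\chi=1$ on $[1/2,1]$, then $E(B)-E(B/2)=E_\chi(B)-E_{\chi(\cdot/2)}(B/2)$. By dyadic summation, it suffices to prove (14) for each $E_\chi$.

Insert the weight $\psi_t$ in the sum and the integral, and call the result $E_t$. Then $E_\chi(B)=\int E_t\,dt$. Let $t_0$ be a large constant.

The range $|t|\le t_0$ gives a single smooth weight with compact support in $\{F\ne0\}$. Divide it by a partition of unity. Pieces supported away from $\Sigma$ contribute $O(1)$ by Poisson summation. The others are patches after permuting coordinates and changing signs. So Lemma 8(b) bounds this range by the first two terms of (14).

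By Lemma 3(a), if $C$ is large and $|t|>C\log B$, the sum in $E_t$ is zero. The integral is $O(B^n/\Delta)$ by (13). By Lemma 2, this range contributes $O(1)$ for large $C$.

For $t_0<|t|\le C\log B$ we claim that
$$E_t\ll B^{r-1}+B^r\frac{\lambda_n}\Delta\min\{1,(\lambda_n/B)^{1/3}\}.\tag{15}$$
Suppose first that $\lambda_n>B$. The number of integer points with $\|\mathbf x\|_t\ll B$ is
$$\ll\prod_j(1+B/\lambda_j)\ll B^{r-1}+B^r\lambda_n/\Delta.$$
The volume is $\ll B^n/\Delta\le B^r\lambda_n/\Delta$. So (15) holds.

Now suppose that $\lambda_n\le B$. Take independent integer vectors $\mathbf b_j$ of norm $\lambda_j$, and put $\mathbf v_j=\lceil\lambda_n/\lambda_j\rceil\mathbf b_j$. These have norm $\asymp\lambda_n$ and span a sublattice of covolume $\asymp\lambda_n^n$, hence of index $\asymp\lambda_n^n/\Delta$. The coordinates defined by $\mathbf x=\lambda_n^{-1}\sum u_j\mathbf v_j$ therefore satisfy $|\mathbf u|\asymp\|\mathbf x\|_t$.

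In these coordinates $|\nabla\rho|\asymp1$ on the support of $\psi_t\chi(\rho)$, by Euler's identity. The uniform derivative bounds let us divide this weight into $O(1)$ pieces. Each piece is either supported away from $\Sigma$, where Poisson summation applies, or is a patch with uniformly bounded data. The complexity is bounded because each graph is a piece of $F^2=1$ in linear coordinates.

The Hessian of $\rho$ annihilates the radial direction, which is uniformly transverse to $\Sigma$. Thus Lemma 9 gives $|\nabla^2g|\gg1$ on each patch. Apply Lemma 8(a) to every coset of the sublattice, with $Y=B/\lambda_n$. We get
$$E_t\ll\frac{\lambda_n^n}\Delta\Big(\frac B{\lambda_n}\Big)^{r-1/3},$$
which proves (15).

It remains to integrate (15). The term $B^{r-1}$ and the $t$ with $\lambda_n\ll\Delta^{3/4}$ contribute $O(B^{r-1/3}(\log B)^d)$. By Lemma 3(b), the rest is
$$\ll B^r\sum_{W\in\mathcal W}\ \sum_{j\ge0}2^j\min\{1,(2^j/B)^{1/3}\}\,\Phi_W(c2^j)$$
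for some $c>0$. By Lemma 2, the inner sum is $O(B^{-\gamma_W}(\log B)^{k_W})$ if $\gamma_W<1/3$, and $O(B^{-1/3+\varepsilon})$ otherwise. ∎

## 7. Estimating the remainder from below

We now show that every term in the two sums of (14) is needed. In both proofs the test function has a nonnegative Fourier transform, so different contributions cannot cancel.

**Lemma 11.** *If $\gamma_W<r$, then $E(B)$ is not $o(B^{r-\gamma_W}(\log B)^{k_W})$.*

*Proof.* Define $\Theta(t)$ by the first equality below. The second is Poisson's formula:
$$\Theta(t)=\sum_{\mathbf x\ne0}e^{-\pi\|\mathbf x\|_t^2/B^2}-\frac{B^n}\Delta=-1+\frac{B^n}\Delta\sum_{\xi\ne0}e^{-\pi B^2(\|\xi\|_t^*)^2}.$$
The two expressions show that $\Theta\ge-\min\{1,B^n/\Delta\}$. If $\Delta/\Delta_W\ge B$, a primitive normal vector of $W$ also gives $\Theta\ge e^{-\pi}B^n/\Delta-1$. Hence, by Lemma 2, for large $B$
$$\int_{\mathcal T}\Theta\,dt\ge e^{-\pi}B^n\Phi_W(B)-2\int_{\mathcal T}\min\{1,B^n/\Delta\}\,dt\gg B^{r-\gamma_W}(\log B)^{k_W},\tag{16}$$
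since the subtracted integral is $O((\log B)^d)$.

Put
$$K(v)=\int_{\mathcal T}\exp\Big(-\pi v^2\sum_ie^{-2t_i}\Big)dt.$$
This function is decreasing, is $O(|\log v|^d)$ near zero, and decays exponentially at infinity. Translating $t$ by $t(\mathbf x)$ gives
$$\int_{\mathcal T}e^{-\pi\|\mathbf x\|_t^2/B^2}dt=K(\rho(\mathbf x)/B).$$
Therefore
$$\int_{\mathcal T}\Theta\,dt=\sum_{\mathbf x\ne0}K(\rho(\mathbf x)/B)-\int_{\mathbb R^n}K(\rho/B)\,d\mathbf x=-\int_0^\infty E(vB)K'(v)\,dv.$$
Recall that $E(v)=-V(F)v^n$ for $v<1$. If the lemma were false, dominated convergence would make the last integral $o(B^{r-\gamma_W}(\log B)^{k_W})$. This contradicts (16). ∎

**Lemma 12.** *If $P$ has rational normal and $\beta_P<1$, then $E(B)$ is not $o(B^{r-\beta_P}(\log B)^{k_P})$.*

*Proof.* Write the tangent hyperplane at $P$ as $\xi_0\cdot\mathbf x=\tau$, with $\xi_0\in\mathbb Z^n$ and $\tau>0$. For $T\ge2$ put
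$$J(v)=v^{-r}e^{-v/T}\cos(2\pi\tau v),\qquad f_t=\psi_t\,J(\rho).$$
Use polar coordinates $\mathbf x=v\omega$ with $\omega\in\Sigma$, so that $d\mathbf x=v^r\,dv\,d\mu(\omega)$ for a positive measure $\mu$. Since $f_t$ is even,
$$\hat f_t(\xi)=\frac12\sum_\pm\int_\Sigma\frac{T\,\psi_t(\omega)\,d\mu(\omega)}{1+4\pi^2T^2(\tau\pm\xi\cdot\omega)^2}\ge0.\tag{17}$$

By a fixed smooth cutoff in $\rho$, write $f_t=f_{t,0}+f_{t,1}$, with $f_{t,0}$ supported in $\rho\le1/2$ and $f_{t,1}$ supported in $\rho\ge1/4$. By (13), $\hat f_{t,0}\ll1/\Delta$. The function $f_{t,1}$ is a Schwartz function. We claim that for a sufficiently large constant $M$,
$$\hat f_{t,1}(\xi)\ll\Delta^{-1}(\|\xi\|_t^*)^{-n-1}\qquad(\|\xi\|^*_t\ge M),$$
uniformly in $t$ and $T$.

To see this, use coordinates orthonormal for $\|\cdot\|_t$, and divide smoothly into ranges $\rho\asymp2^j$. The phases $\pm\tau\rho-\xi\cdot\mathbf x$ have gradient $\gg\|\xi\|_t^*$. Integrating by parts $n+1$ times bounds the $j$th piece by $O(\Delta^{-1}2^j(2^j\|\xi\|_t^*)^{-n-1})$. Summing over $j$ proves the claim.

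As $\lambda_n^*\ll1$, there are $O(\Delta Y^n)$ integer vectors with $\|\xi\|_t^*\le Y$ when $Y\ge1$. Poisson's formula for $f_{t,1}$ now gives
$$\sum_{\mathbf x\ne0}f_t(\mathbf x)=\sum_\xi\hat f_{t,1}(\xi)=\sum_{\|\xi\|_t^*\le M}\hat f_t(\xi)+O(1).\tag{18}$$
The $t$ for which $\psi_t$ is nonzero somewhere in a fixed small neighbourhood of $P$ form a bounded set. Enlarge $M$ so that $\|\xi_0\|_t^*\le M$ on this set.

Integrate (18) over $|t|\le C\log T$. By Lemma 3(a), for large $C$ every integer point with $0<\rho\le T^2$ receives weight 1. The points with $\rho>T^2$ contribute $O(1)$, since $N_F(m)\ll m^{n/d}$. On the right keep only $\xi_0$, as (17) permits. By (3),
$$\sum_{\mathbf x\ne0}J(\rho(\mathbf x))\ge c\,T^{1-\beta_P}(\log T)^{k_P}-O((\log T)^d)\tag{19}$$
for some $c>0$.

On the other hand, $\int_{1/2}^\infty J(v)v^r\,dv\ll1$. Partial summation therefore gives
$$\sum_{\mathbf x\ne0}J(\rho(\mathbf x))\ll1+\int_{1/2}^\infty|E(v)|v^{-r}e^{-v/T}\,dv.$$
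If the lemma were false, this would be $o(T^{1-\beta_P}(\log T)^{k_P})$. This contradicts (19). ∎

## 8. Proof of the theorems

*Proof of Theorem 2.* Put $B=m^{1/d}$. If $\kappa\ge1/3$, the two sums in (14) are empty and we are done.

Suppose $\kappa<1/3$. By Lemmas 11 and 12, $E(B)$ is not $O(B^{r-\kappa-\varepsilon})$ for any $\varepsilon>0$. Every $\beta_P$ and $\gamma_W$ in (14) is at least $\kappa$. So the largest term of (14) is $B^{r-\kappa}(\log B)^k$, where $k$ is one of the $k_P$ or $k_W$ and hence at most $n-2$. By the same two lemmas, $E(B)$ is not $o$ of this term. ∎

*Proof of Theorem 3.* The bound for $\beta(F)$ is Lemma 4. If $r=1$, then $\gamma(F)=1$, so assume $r\ge2$.

Let $Z$ be a nonzero real edge of dimension $z$ in a rational hyperplane, and let $h=h(Z)$ be as in Lemma 6. Since $z\le r-1$,
$$r-\frac{dz}{w(Z)}=\frac{r^2h}{dz+rh}\ge\frac{r^2h}{d(r-1)+rh}.\tag{20}$$
The last expression increases with $h$. It equals $1/r$ at $h=d/(r(r+1))$, and by (8) it equals $\gamma_0$ at $h=D/r$. So Lemma 6 gives the bound for $\gamma(F)$.

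If the discriminant is nonzero, then $w(Z)=d-n+z$. The left side of (20) is then at least $1-2(n-2)/(d-2)$. This is at least $1/3$ when $d\ge3n-4$. ∎

The Corollary follows from Theorems 2 and 3 and Lemma 5, since its hypothesis gives $\beta_0<1/3$.

*Proof of Theorem 1.* As $d\ge2r(r+1)$, we have $\delta\le\beta_0\le1/4$. We also have $\gamma_0\le1/r$, by (8) if $r\ge2$ and because $\gamma_0=1$ if $r=1$. Theorem 3 therefore gives $\kappa\ge\delta$, and the upper bound follows from Theorem 2.

If $\delta=\beta_0$, take the form of Lemma 5. Otherwise $r\ge2$ and $s\ge2$, and we take the form of Lemma 7. In either case $\kappa=\delta$. By Theorem 2, $R_F(m)$ is not $o(m^{(n-1-\delta)/d})$.

Finally let $n\ge6$. By (8),
$$\gamma_0<\frac{2r^2}{(r-1)d}\le\beta_0.$$
So the only terms of (14) with exponent $r-\delta$ come from hyperplanes with $\gamma_W=\gamma_0$. In our range Lemma 6 gives $h\ge D/r$. By (20), an edge attaining $\gamma_0$ must then have dimension $r-1$. A chain of such edges has only one member. Hence $k_W=0$, and no logarithm occurs. ∎
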